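\documentclass[11pt]{amsart}
\usepackage{lmodern}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\BA}{\mathbb{A}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\sY}{\mathsf{Y}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\FM}{\phi_{\mathrm{FM}}}
\newcommand{\dbar}{\bar{\partial}}

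\begin{document}
\title[A global Fourier--Mukai/Decomposition correspondence]{A global Fourier--Mukai/Decomposition correspondence for Lagrangian fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For an integrable system $\pi: M\to B$, Maulik, Shen, and Yin conjectured that the Fourier--Mukai transform of $\Omega^k_M$ agrees, on the formal neighborhood of the zero section of the relative Picard space, with the associated graded of the $k$-th Hodge module in the decomposition theorem. We prove a correspondence on the whole Picard space. It holds for every projective Lagrangian fibration over a nonsingular base: no section is needed, and the fibers may be reducible or nonreduced. Near each point, the transform is the associated graded of the $k$-th Hodge module in the decomposition theorem for a rank one local system of finite order.

Examples show that the local systems cannot be omitted, and that the correspondence does not in general extend to the boundary of a compactified dual fibration.
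\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

\subsection{The Fourier--Mukai/Decomposition correspondence}
In this paper, a \emph{Lagrangian fibration} is a projective surjective morphism of connected complex manifolds with connected fibers
\[
\pi:(M,\sigma)\to B,\qquad \dim M=2\dim B=2n,
\]
where $\sigma$ is a closed holomorphic symplectic form vanishing on the smooth fibers. We fix a relatively ample line bundle $\Theta$. We write $M_U=\pi^{-1}(U)$ for $U\subset B$ open, and $M_b$ for the scheme-theoretic fiber over $b$.

Let $\pi_P: P=\Pic^\tau(M/B)\to B$ be the space of numerically trivial line bundles on the fibers; it contains $\Pic^0(M/B)$ as an open subset. The universal line bundle $\CL$ on $M\times_BP$ defines
\[
\FM(\Omega_M^k)=Rq_{P*}(q_M^*\Omega_M^k\otimes\CL^\vee)\otimes\pi_P^*\omega_B^\vee[n],
\]
with $q_M,q_P$ the projections. If $\pi$ has no section, this is a twisted complex; see Section~\ref{sec:exp}. On the topological side we have the Hodge modules $P_k={}^{\mathfrak p}\CH^k(R\pi_*\BQ_M[n])$, and their Hodge filtrations give coherent sheaves $\gr(P_k)$ on $T^*B$.

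Maulik, Shen, and Yin \cite{MSY} consider \emph{integrable systems}, which are the algebraic Lagrangian fibrations with integral fibers and a section. They use $\sigma$ and $\Theta$ to identify the formal neighborhoods $\hat B$ of the zero sections of $P$ and $T^*B$, and they conjecture that
\begin{equation}\label{eq:MSY}
\FM(\Omega_M^k)|_{\hat B}\simeq\gr(P_k)|_{\hat B}.
\end{equation}
They show that $\FM(\Omega^k_M)$ is a Cohen--Macaulay sheaf and bound its support along $\hat B$. They prove \eqref{eq:MSY} for smooth fibrations, and for elliptic surfaces with nodal fibers over a non-proper curve.

When there are singular fibers, the support of $\FM(\Omega_M^k)$ extends away from the zero section, and it may have components which never meet it. Thus \eqref{eq:MSY} concerns only a part of this sheaf. Our goal is to describe the sheaf at every point of $P$, with no assumption on the fibers.

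\subsection{The global correspondence}
Let $L$ be a unitary local system on $M_U$; all our local systems on $M_U$ have rank one. It determines complex Hodge modules on $U$ and a local biholomorphism
\[
P_k(L):={}^{\mathfrak p}\CH^k(R\pi_*L[n]),\qquad e_L:T^*U\to P,\quad \xi\mapsto L^\vee\otimes\exp(\xi).
\]
Here $T^*B$ is identified with the Lie algebra of $P$ by means of $\sigma$ and $\Theta$. Our main result says that these charts describe $\FM(\Omega_M^k)$ everywhere.

\begin{thm}[Global correspondence]\label{thm:main}
Let $\pi:M\to B$ be a Lagrangian fibration. Then each $\FM(\Omega_M^k)$ is a Cohen--Macaulay sheaf of pure dimension $n$ on $P$. To every unitary local system $L$ on an open set $M_U$ there is attached an analytic Zariski open subset $W_L\subset T^*U$ containing the zero section, and the following hold.
\begin{enumerate}
\item[(i)] For all $k$ we have
\[
e_L^*\,\FM(\Omega_M^k)|_{W_L}\simeq\gr(P_k(L))|_{W_L},
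\]
and $W_L$ is the largest open set with this property.
\item[(ii)] The open sets $e_L(W_L)$ cover $P$. Those with $L$ of finite order already cover $P$.
\item[(iii)] On all of $T^*U$, the sheaf $\gr(P_k(L))$ is the $k$-th cohomology of the complex
\[
e_L^*\,\FM(\CO_M)\xrightarrow{d}e_L^*\,\FM(\Omega^1_M)\xrightarrow{d}\cdots\xrightarrow{d}e_L^*\,\FM(\Omega_M^{2n}),
\]
where $d$ is induced by the tautological $1$-form of $T^*U$.
\end{enumerate}
\end{thm}

There is a canonical choice of chart at each point. Every $l\in P$ has a polar decomposition $l=L^\vee\otimes\exp(\xi)$ into a unitary part and a noncompact part, and we prove that $\xi\in W_L$ (Theorem~\ref{thm:polar}).

\subsection{Supports and cohomology of the fibers}
Theorem~\ref{thm:main} computes the support of the transform exactly. It also computes the cohomology of $\Omega_M^k$ on any fiber, twisted by any numerically trivial line bundle.

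\begin{cor}\label{cor:supp}
For any Lagrangian fibration and any $k$, we have
\[
\mathrm{supp}\,\FM(\Omega_M^k)=\bigcup_{(U,L)}e_L\big(\mathrm{SS}(P_k(L))\big),
\]
where $\mathrm{SS}$ is the singular support and $L$ runs through the local systems of finite order. If $l=L^\vee\otimes\exp(\xi)$ is the polar decomposition of $l\in\Pic^\tau(M_b)$, then
\[
H^{n-j}(M_b,\Omega_M^k\otimes l^\vee)\simeq\mathrm{Tor}_j^{\CO_{T^*B,\xi}}\big(\gr(P_k(L))_\xi,\BC\big).
\]
\end{cor}

The statement \eqref{eq:MSY} corresponds to taking $L$ trivial and completing along the zero section. Since it is an algebraic statement with a normalized kernel, a short additional argument is needed.

\begin{cor}\label{cor:MSY}
The isomorphism \eqref{eq:MSY} holds for every integrable system.
\end{cor}

\subsection{Sharpness}
One might hope that the untwisted modules $P_k$ suffice when the fibers are integral. One might also hope to replace $P$ by a compactified dual fibration $\check M$, as in the rough form of the correspondence in \cite[Section 0.1]{MSY}. Neither is possible.

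\begin{prop}\label{prop:sharp}
\leavevmode
\begin{enumerate}
\item[(i)] There is a $4$-dimensional integrable system for which the support of $\FM(\Omega_M^1)$ contains a point of $\Pic^0(M/B)$ outside $\bigcup_k\exp(\mathrm{SS}(P_k))$.
\item[(ii)] There is a $2$-dimensional integrable system, and a point $x$ of its relative compactified Jacobian $\check M$, with the following property. No local biholomorphism identifies a coherent extension of $\FM(\Omega^1_M)$ near $x$ with the associated graded of a Hodge module on a curve.
\end{enumerate}
\end{prop}

\subsection{Strategy and relations to other work}

\subsubsection{The proof}
The sheaves $\gr(P_k(L))$ are the direct images of a Koszul complex on $M\times_BT^*B$. We show that this complex is unchanged by tensoring with the Poincar\'e bundle, which gives Theorem~\ref{thm:main}(iii). It then remains to find the locus where $d=0$. Relative Hard Lefschetz shows that this locus contains the zero section, and the Cohen--Macaulay property spreads the vanishing along the conical components of the support. Finally, the local invariant cycle theorem shows that all branches of the support through a given point $l$ are conical about one common center, namely the unitary part of $l$.

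\subsubsection{The perverse--Hodge symmetry}
Apart from \cite{MSY}, the closest earlier work is that of Schnell \cite{Sch}. For arbitrary K\"ahler Lagrangian fibrations, he proved the symmetry conjectured by Shen and Yin \cite{SY}. He also matched $\gr(P_k)$, under the BGG correspondence, with the associated graded of $R\pi_*\Omega_M^k$ for the perverse filtration. This is a linearized form of \eqref{eq:MSY}. Two ideas used below are his: to let a $1$-form on $B$ act on forms on $M$ in three ways, and to compare the actions through Weyl elements. Lemma~\ref{lem:filt}(c,d) is a pointwise version, with coefficients, of his symplectic relative Hard Lefschetz theorem; we give a direct proof.

\subsubsection{Group actions and generic vanishing}
Our bound on the dimension of the support adapts arguments of Arinkin--Fedorov \cite{AF} and of \cite[Section 4]{MSY}. For integral fibers, Lemma~\ref{lem:affine} is essentially contained in \cite{AF,MS}. Group actions on arbitrary fibers are studied in depth by de Cataldo--Kim--Schnell \cite{dCKS}; we need only the Hamiltonian flows. The torsion translates in Corollary~\ref{cor:supp} are analogous to those in generic vanishing theory \cite{GL,Si,PS}.

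\section{Picard spaces}

\subsection{Overview}
We construct the charts $e_L$ and the polar decomposition. We then study line bundles on a singular fiber by restricting them to an abelian variety inside it.

\subsection{Exponential charts}\label{sec:exp}
Let $t_1,\dots,t_n$ be local coordinates on $B$, and let $\xi_1,\dots,\xi_n$ be the corresponding fiber coordinates of $p:T^*B\to B$. We omit pullbacks of forms from the notation. Define vector fields $v_j$ on $M$ by $\iota_{v_j}\sigma=-dt_j$. They annihilate the $t_i$, they commute, and they integrate to an action of $\BC^n$ over the coordinate chart \cite[Section 2.1]{dCKS}. Let $\eta$ be a Chern form of $\Theta$. Then $\theta_j:=\iota_{v_j}\eta$ is a $\dbar$-closed $(0,1)$-form.

\begin{thm}[Matsushita \cite{Ma1,Ma2}; see \cite{Sch} for the analytic case]\label{thm:Mat}
Every fiber of $\pi$ has dimension $n$, and $\sigma$ pulls back to zero on a resolution of its reduction. The assignment $dt_j\mapsto[\theta_j]$ induces isomorphisms $\Omega_B^i\simeq R^i\pi_*\CO_M$.
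\end{thm}

Hence $\pi$ is flat and the sheaves $R^i\pi_*\CO_M$ commute with base change. In particular $H^0(M_b,\CO_{M_b})=\BC$, and from now on we identify
\[
T_b^*B=H^1(M_b,\CO_{M_b}).
\]
Let $X=M\times_BT^*B$, with projections $q_M:X\to M$ and $q:X\to T^*B$. The expressions
\[
\lambda=\sum_j\xi_j\,dt_j,\qquad v=\sum_j\xi_jv_j,\qquad\theta=\sum_j\xi_j\theta_j
\]
do not depend on the coordinates. Let $\CN$ be the trivial smooth line bundle on $X$ with the holomorphic structure $\dbar+\theta$. For a unitary local system $L$ on $M_U$, we define $e_L:T^*U\to P$ as the classifying map of $(q_M^*L\otimes\CN)^\vee$. For trivial $L$ we denote it by $\exp$.

For a germ $(S,s)\to(B,b)$, the exponential sequence along the fiber over $s$ reads
\[
0\to H^1(M_b,\BZ(1))\to\Omega^1_{B,b}\otimes\CO_{S,s}\to H^1(M_b,\CO^*_{M\times_BS})\to H^2(M_b,\BZ(1)).
\]
Every torsion class in the last group comes from a local system of finite order. It follows that $P$ is a complex manifold, possibly non-Hausdorff, and that the $e_L$ are local biholomorphisms. Their images cover $P$, even if $L$ is required to have finite order.

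The universal bundle exists locally on $P$, and it is unique up to a line bundle on $P$. On the chart $e_L$ we always use the family $(q_M^*L\otimes\CN)^\vee$, so that
\[
\CF_k(L):=e_L^*\,\FM(\Omega_M^k)=Rq_*\big(q_M^*(\Omega_M^k\otimes L)\otimes\CN\big)\otimes p^*\omega_B^\vee[n].
\]
Any other choice changes this by a line bundle on $T^*U$, which is trivial if $U$ is a ball.

A class $\gamma\in H^1(M_U,\BR(1))$ defines a unitary local system $L_\gamma$, with connection $d+\gamma$. Its image in $R^1\pi_*\CO_M$ is a holomorphic section $b\mapsto\gamma(b)$ of $T^*U$, and
\begin{equation}\label{eq:translate}
e_{L\otimes L_\gamma}(\xi)=e_L(\xi+\gamma).
\end{equation}
We call a neighborhood $U$ of $b$ \emph{small} if $H^*(M_U,\BZ)\to H^*(M_b,\BZ)$ is an isomorphism. Such neighborhoods form a basis. Over them, every unitary local system on $M_b$ extends, and $L_\gamma$ has finite order if $\gamma\in H^1(M_U,\BQ(1))$.

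\subsection{Polar decomposition}
Let $Z$ be a projective scheme. The affine part of $\Pic^0(Z)$ in the Chevalley decomposition has the form $(\BC^*)^a\times\BC^u$. We denote by
\[
\fr^+(Z)\subset\fr(Z)\subset H^1(Z,\CO_Z)
\]
the Lie algebras of $(\BR_{>0})^a\times\BC^u$ and of $(\BC^*)^a\times\BC^u$. The kernel of the exponential map is the discrete group $H^1(Z,\BZ(1))$, which is an extension of the period lattice of the abelian quotient by the fundamental group of $(\BC^*)^a$. Therefore
\begin{equation}\label{eq:polar}
H^1(Z,\CO_Z)=H^1(Z,\BR(1))\oplus\fr^+(Z).
\end{equation}
Pullback along a morphism of projective schemes is a homomorphism of algebraic groups. So it preserves $\fr$ and both summands of \eqref{eq:polar}.

Write $\fr_b^+\subset\fr_b\subset T_b^*B$ for these spaces when $Z=M_b$. The groups $H^1(M_b,\mathrm{U}(1))$ and $\Pic^\tau(M_b)$ have the same component group, namely the torsion of $H^2(M_b,\BZ(1))$. Thus every $l\in\Pic^\tau(M_b)$ is uniquely of the form
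\[
l=L^\vee\otimes\exp(\xi),\qquad L\in H^1(M_b,\mathrm{U}(1)),\quad\xi\in\fr_b^+.
\]
This is the \emph{polar decomposition} of $l$.

\subsection{Closed orbits}
Let $\Lambda\subset T^*B$ be the set of covectors $\xi\in T_b^*B$ whose pullback to $M$ vanishes at some point of $M_b$. It is the image under $q$ of the zero locus of $\lambda\in H^0(X,q_M^*\Omega_M^1)$, so it is closed, analytic, and conical. If we stratify $\pi$ so that strata map submersively to strata, then $\Lambda$ lies in the union of the conormal bundles of the strata of $B$. Hence $\dim\Lambda\le n$, and for every locally closed submanifold $Z\subset B$ we have
\begin{equation}\label{eq:iso}
\Lambda\cap T_z^*B\subset(T_Z^*B)_z
\end{equation}
for all $z$ in a dense open subset of $Z$.

Fix $b\in B$, and let $M_b'\supset M_b$ be the projective scheme defined by $\mathfrak m_b^2$. The flows of the $v_j$ act on $M_b'$. Let $G\subset\mathrm{Aut}^0(M_b')$ be the Zariski closure of the group they generate. It is a connected commutative algebraic group preserving $M_b$. We choose a closed orbit
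\[
J_b\subset M_b,
\]
which is an abelian variety.

The stabilizer $G_x$ of any point is affine. Indeed, its largest anti-affine subgroup has no nontrivial linear representations, so it acts trivially on all infinitesimal neighborhoods of each of its fixed points. Its fixed locus is then open and closed in the connected scheme $M_b'$, and so this subgroup is trivial.

\begin{lem}\label{lem:affine}
Let $Y\to M_b$ be a surjective morphism from a nonsingular projective scheme. For $\xi\in T_b^*B=H^1(M_b,\CO_{M_b})$, the following are equivalent:
\[
\textup{(a) }\xi\in\Lambda,\qquad\textup{(b) }\xi\in\fr_b,\qquad\textup{(c) }\xi|_Y=0,\qquad\textup{(d) }\xi|_{J_b}=0.
\]
\end{lem}

\begin{proof}
Condition (a) says that $v_\xi=\sum\xi_jv_j$ vanishes at some $x\in M_b$. In that case $v_\xi\in\mathrm{Lie}(G_x)$. The differential of the morphism
\[
G\to\Pic^0(M_b),\qquad g\mapsto g^*\Theta\otimes\Theta^\vee
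\]
sends $v_\xi$ to $\xi$, up to a nonzero constant. Any morphism from the connected affine group $G_x^0$ to the abelian quotient of $\Pic^0(M_b)$ is constant, which gives (b).

Next, (b) implies (c) because $\fr(Y)=0$. Assume (c), and let $Y'$ be a resolution of a component of $Y\times_{M_b}J_b$ which surjects onto $J_b$. The map $H^1(J_b,\CO)\to H^1(Y',\CO)$ is injective, so (d) follows. Finally, $v_\xi$ is tangent to $J_b$, and $\xi|_{J_b}$ is its contraction with an ample class on this abelian variety. So (d) forces $v_\xi$ to vanish along $J_b$, which gives (a).
\end{proof}

\begin{lem}\label{lem:orbit}
\leavevmode
\begin{enumerate}
\item[(a)] The bundles $l\in\Pic^\tau(M_b)$ with $H^*(M_b,\Omega_M^k\otimes l)\neq0$ have only countably many restrictions to $J_b$.
\item[(b)] If $L$ is a rank one local system with $H^*(M_b,L)\neq0$, then $L|_{J_b}$ has finite order.
\end{enumerate}
\end{lem}

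\begin{proof}
Let $\mu:G\times M_b\to M_b$ be the action, and let $o:G\to J_b$ be an orbit map.

(a) The bundle $E=\Omega^k_M|_{M_b}=\Omega^k_{M_b'}|_{M_b}$ is $G$-equivariant. The flows act trivially on the vector bundle $R^1\pi_*\CO_M$, since they do so over the smooth locus. They also fix every local system up to isomorphism. So they fix the class of $l$, and hence so does their Zariski closure $G$. By the seesaw principle, $\mu^*l\simeq\chi\boxtimes l$ with $\chi=o^*l$. Thus
\[
\mu^*(E\otimes l)\simeq\chi\boxtimes(E\otimes l).
\]
Choose $j$ with $H=H^j(M_b,E\otimes l)\neq0$. Taking the $j$-th direct image on $G$ gives $\CO_G\otimes H\simeq\chi\otimes H$, and taking determinants shows that $\chi$ is torsion.

It remains to see that $o^*:\Pic(J_b)\to\Pic(G)$ has countable kernel. Extend $o$ to a nonsingular projective compactification $\overline G$. Then $\Pic(J_b)\to\Pic(\overline G)$ has finite kernel, and the kernel of $\Pic(\overline G)\to\Pic(G)$ is generated by the boundary divisors.

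(b) We have $\mu^*L\simeq\chi\boxtimes L$ with $\chi=o^*L$. The same direct image argument shows that the local system $\chi$ is trivial. The image of $\pi_1(G)$ in $\pi_1(J_b)$ has finite index, because a stabilizer has finitely many components.
\end{proof}

\section{Fourier--Mukai I: the Koszul complex}

\subsection{Overview}
We prove the Cohen--Macaulay property and Theorem~\ref{thm:main}(iii). We fix a unitary local system $L$ on $M_U$, work over $U$, and write $\CF_k=\CF_k(L)$.

\subsection{Hodge modules}
Consider the direct image of the Koszul complex of $\lambda$:
\[
\CK=Rq_*\big(q_M^*(\Omega_M^\bullet\otimes L),\ \lambda\wedge\big)\otimes p^*\omega_B^\vee[n].
\]
We use the following form of Saito's direct image theorem.

\begin{thm}[Laumon, Saito]\label{thm:Saito}
We have $\CH^k(\CK)\simeq\gr(P_k(L))$. Wedge product with $\eta$ or $\sigma$ induces on $\CH^k(\CK)$ the associated graded of the cup product $P_k(L)\to P_{k+2}(L)$ with its cohomology class. For $j\ge0$, the map
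\[
\eta^j:\gr(P_{n-j}(L))\to\gr(P_{n+j}(L))
\]
is an isomorphism. Moreover $\CK\simeq\bigoplus_k\gr(P_k(L))[-k]$ and $R\pi_*L[n]\simeq\bigoplus_kP_k(L)[-k]$.
\end{thm}

Laumon's formula \cite{La} (see \cite[Theorem 2.4]{PS}) identifies $\CK$ with the associated graded of the filtered direct image of $\CO_M\otimes L$. The other assertions follow from strictness and relative Hard Lefschetz \cite[Th\'eor\`eme 5.3.1]{Sa}, together with Deligne's splitting criterion \cite{De}. These apply because $L$ is a direct summand of the complexification of a polarized real variation of Hodge structure of type $(0,0)$. See \cite{PPS,SS} for real and complex coefficients.

The Koszul complex is exact where $\lambda\neq0$, so
\begin{equation}\label{eq:SS}
\mathrm{SS}(P_k(L))=\mathrm{supp}\,\gr(P_k(L))\subset\Lambda.
\end{equation}

\subsection{Twisting by the Poincar\'e bundle}
Let $\CK'$ be defined like $\CK$, but with the Koszul complex tensored by $\CN$. We compute both with the Dolbeault resolution on $X$. Set
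\[
\CA=\bigoplus_{a,c}q_*\CA_X^{0,c}\big(q_M^*(\Omega_M^a\otimes L)\big)\otimes p^*\omega_B^\vee,
\]
with the $(a,c)$ summand in degree $a+c-n$. Forms act on $\CA$ by wedge product, with the usual sign rule. Then
\[
\CK=(\CA,\dbar+\lambda),\qquad\CK'=(\CA,\dbar+\theta+\lambda).
\]
The summands with $a>m$ form a subcomplex $\CK'_{>m}\subset\CK'$. The graded pieces of this filtration are the $\CF_a[-a]$.

\begin{prop}\label{prop:twist}
There is an isomorphism of complexes $\CK\simeq\CK'$.
\end{prop}

\begin{proof}
The operator $\sE=\sigma\wedge$ on $\bigoplus_a\Omega_M^a$ belongs to an $\CO_M$-linear $\mathfrak{sl}_2$-triple in which $\Omega_M^a$ has weight $a-n$. Let $\sF$ be the lowering operator. We have $[\sE,\iota_{v_j}]=dt_j$ and $[\sE,dt_j]=0$. Since $\iota_{v_j}$ has weight $-1$, the operators $\iota_{v_j}$ and $dt_j$ span a standard representation of $\mathfrak{sl}_2$. In particular
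\begin{equation}\label{eq:F}
[\sF,\lambda]=\iota_v.
\end{equation}
Define $\sN=[\sF,\eta]$. This is an $\CO_{T^*U}$-linear operator of degree $0$ on $\CA$. It lowers $a$ by one, so it is nilpotent. It commutes with $\dbar$ and $\theta$, because $\sF$ and $\eta$ do. Since $[\eta,\lambda]=0$, the Jacobi identity gives
\[
[\sN,\lambda]=[[\sF,\lambda],\eta]=[\iota_v,\eta]=\theta.
\]
Therefore $\exp(\sN)\,(\dbar+\lambda)\exp(-\sN)=\dbar+\theta+\lambda$, and $\exp(\sN)$ is the required isomorphism.
\end{proof}

\subsection{Cohen--Macaulay sheaves}\label{sec:CM}
Let $S_L\subset T^*U$ be the union of the supports of the $\CF_k$, a reduced closed analytic subset. We call $s\in S_L$ \emph{general} if it has a nonsingular neighborhood $S^\circ\subset S_L$ such that:
\begin{enumerate}
\item[(i)] $p$ is a submersion with connected fibers from $S^\circ$ onto a connected locally closed submanifold $Z\subset U$, and
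\item[(ii)] the inclusion \eqref{eq:iso} holds for every $z\in Z$.
\end{enumerate}
General points are dense in $S_L$ by the constant rank theorem.

\begin{prop}\label{prop:CM}
In this situation, the fiber of $S^\circ$ over $z\in Z$ lies in one coset of $\fr_z$. Each $\CF_k$ is a sheaf in degree $0$, which is zero or Cohen--Macaulay of pure dimension $n$.
\end{prop}

\begin{proof}
By base change, $\xi\in T_z^*B$ lies in $S_L$ if and only if $H^*(M_z,\Omega_M^k\otimes e_L(\xi)^\vee)\neq0$ for some $k$. By Lemma~\ref{lem:orbit}(a), such $\xi$ have countably many images in $H^1(J_z,\CO)$. By Lemma~\ref{lem:affine}, they therefore lie in countably many cosets of $\fr_z$. A connected manifold of such points lies in a single coset. By \eqref{eq:iso} and Lemma~\ref{lem:affine}, we obtain
\[
\dim S^\circ\le\dim Z+\dim\fr_z\le n.
\]
Thus $S_L$ has codimension at least $n$.

Since $q$ is proper and flat of relative dimension $n$, the object $\CF_k$ is locally a complex of finite free modules in degrees $[-n,0]$. It is exact outside a subset of codimension at least $n$. By the acyclicity lemma it is a resolution of its $0$-th cohomology. This sheaf has projective dimension at most $n$ and codimension at least $n$, which proves the claim.
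\end{proof}

The spectral sequence of the filtration $\CK'_{>m}$ now has a single row. Let $d_k:\CF_k\to\CF_{k+1}$ be the map induced by $\lambda$. Theorem~\ref{thm:Saito} and Proposition~\ref{prop:twist} give
\begin{equation}\label{eq:complex}
\gr(P_k(L))\simeq\CH^k(\CK')\simeq\ker d_k/\operatorname{im}d_{k-1}.
\end{equation}
This is Theorem~\ref{thm:main}(iii).

\section{Fourier--Mukai II: the zero section}

\subsection{Overview}
This section proves the following.

\begin{thm}\label{thm:zero}
The maps $d_k$ vanish in a neighborhood of the zero section of $T^*U$.
\end{thm}

The complex $\CK\simeq\CK'$ has two filtrations, one by canonical truncations and one by the degree $a$. We show that they are opposite along the zero section.

\subsection{The perverse filtration at a point}
Fix $b\in U$ and center the coordinates $t_j$ at $b$. Let $C$ be the stalk of $\CK$ at $0\in T_b^*B$. Its derived tensor product with the residue field is the Koszul complex
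\[
\widetilde C=C\otimes{\textstyle\bigwedge}[\epsilon_1,\dots,\epsilon_n,\epsilon_1',\dots,\epsilon_n'],\qquad
D=\dbar+\lambda+\sum_j\xi_j\frac{\partial}{\partial\epsilon_j}+\sum_jt_j\frac{\partial}{\partial\epsilon_j'},
\]
where $\epsilon_j,\epsilon_j'$ have degree $-1$. Let $V=H^*(\widetilde C)$. By base change, restricting to $M\subset X$ and setting $\epsilon_j=0$ gives an identification
\begin{equation}\label{eq:V}
V=\bigoplus_aV^a,\qquad V^a=H^*(M_b,\Omega_M^a\otimes L|_{M_b}).
\end{equation}
The operators $\sE$, $\sF$, $\eta$, and $\sN=[\sF,\eta]$ act on this finite-dimensional space.

Since $\CK$ splits, the spaces $V_{\le i}:=H^*(\tau_{\le i}C\otimes^L\BC)$ form a filtration of $V$. Its graded pieces are
\[
\overline V_i=\mathrm{Tor}_*(\gr(P_i(L)),\BC).
\]
Let $\widetilde C_{\le i}\subset\widetilde C$ be the span of the terms whose factor in $C$ has degree at most $i$. If a cocycle lies in $\widetilde C_{\le i}$, then its component of degree $i$ in $C$ is closed for $\dbar+\lambda$. Hence
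\begin{equation}\label{eq:cocycle}
V_{\le i}=\{\text{classes of cocycles in }\widetilde C_{\le i}\}.
\end{equation}

\begin{lem}\label{lem:filt}
\leavevmode
\begin{enumerate}
\item[(a)] $V_{\le i}$ is the sum of its intersections with the $V^a$.
\item[(b)] $\eta V_{\le i}\subset V_{\le i+2}$, and $\eta^j:\overline V_{n-j}\to\overline V_{n+j}$ is bijective for $j\ge0$.
\item[(c)] $\sE V_{\le i}\subset V_{\le i+1}$.
\item[(d)] $\sF V_{\le i}\subset V_{\le i-1}$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Let $u\in\BC^*$ act on $\widetilde C$ by rescaling $\xi_j$ and $\epsilon_j$ by $u^{-1}$, and $\Omega_M^a$ by $u^a$. This action commutes with $D$ and preserves $\widetilde C_{\le i}$. It induces multiplication by $u^a$ on $V^a$.

(b) This follows from Theorem~\ref{thm:Saito}.

(c) The operator $\sE$ is a chain map of degree $2$ on $C$, so it suffices to show that it vanishes on $H^*(C)$. Choose a nonsingular projective hypercover $Y_\bullet\to M_b$ with $Y_0$ a resolution of the reduced fiber. The de Rham complex of $Y_\bullet$ computes $H^*(M_b,\BC)$. In it, the class of $\sigma$ is represented by $\sigma|_{Y_0}$, which is zero by Theorem~\ref{thm:Mat}. So the class of $\sigma$ vanishes over a small neighborhood of $b$, and we conclude by Theorem~\ref{thm:Saito}.

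(d) By \eqref{eq:F} we have $[\sF,D]=\sum_j\xi_j\iota_{v_j}$. Each $\iota_{v_j}$ anticommutes with $D$, because $v_j$ is holomorphic and annihilates all the $t_i$. Thus $[\epsilon_j\iota_{v_j},D]=-\xi_j\iota_{v_j}$, and
\[
\widetilde\sF=\sF+\sum_j\epsilon_j\iota_{v_j}
\]
commutes with $D$. Under \eqref{eq:V} it induces $\sF$. Since $\widetilde\sF$ maps $\widetilde C_{\le i}$ into $\widetilde C_{\le i-1}$, the claim follows from \eqref{eq:cocycle}.
\end{proof}

\subsection{Opposite filtrations}

\begin{prop}\label{prop:opp}
For every $m$, the following composition is bijective:
\begin{equation}\label{eq:opp}
V_{\le m}\xrightarrow{\exp(\sN)}V\longrightarrow V\Big/\bigoplus_{a>m}V^a.
\end{equation}
\end{prop}

\begin{proof}
By Lemma~\ref{lem:filt}, the space $\overline V=\bigoplus_{i,a}\overline V_i^a$ is bigraded. The operators $\sE$, $\sF$, $\eta$, $\sN$ induce operators on it, of respective bidegrees
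\[
(1,2),\qquad(-1,-2),\qquad(2,1),\qquad(1,-1)
\]
in $(i,a)$. We keep the same names for them.

\medskip\noindent{\bf Step 1.}
The operators $\sE,\sF$ generate an action of $\mathfrak{sl}_2$ on $\overline V$ with weights $a-n$. This action preserves $2i-a$. So its Weyl element $w$ maps $\overline V_i^a$ onto $\overline V_{i-a+n}^{2n-a}$, and it carries the grading by $i-n$ to the grading by $i-a$.

The operator $\eta$ has weight $1$ and commutes with $\sE$. Hence $\eta$ and $\sN=[\sF,\eta]$ transform as the standard representation, and $w\eta w^{-1}=\pm\sN$. By Lemma~\ref{lem:filt}(b), the operator $\sN$ satisfies Hard Lefschetz for the grading by $i-a$.

\medskip\noindent{\bf Step 2.}
Filter $V$ by the subspaces $\sum_aV^a\cap V_{\le c-a}$, for $c\in\BZ$. They are preserved by $\sN$, and the graded pieces are $Q=\bigoplus_{i+a=c}\overline V_i^a$. It suffices to prove that \eqref{eq:opp} is bijective on each graded piece.

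By Step 1, $Q$ is a representation of $\mathfrak{sl}_2$ with weights $i-a$ and raising operator $\sN$. Put $r=2m-c$. On $Q$, the condition $i\le m$ means that the weight is at most $r$, and $a>m$ means that it is less than $-r$. So we must show that
\[
\exp(\sN)Q_{\le r}\oplus Q_{<-r}=Q.
\]
Let $\sY$ be the lowering operator and $w'$ the Weyl element, so that $\exp(\sN)=\exp(\sY)\,w'\exp(\sY)$. Then
\[
\exp(\sN)Q_{\le r}=\exp(\sY)Q_{\ge-r},\qquad Q_{<-r}=\exp(\sY)Q_{<-r}.
\]
These two subspaces are complementary.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:zero}]
Consider the morphism of complexes with bounded coherent cohomology
\[
\tau_{\le m}\CK\xrightarrow{\exp(\sN)}\CK'\longrightarrow\CK'/\CK'_{>m}.
\]
Both $\lambda$ and $\theta$ vanish on $M\subset X$, so its derived fiber at $0\in T_b^*B$ is \eqref{eq:opp}. By Nakayama's lemma it is a quasi-isomorphism near this point. Under \eqref{eq:complex}, the induced map on $\CH^m$ is the inclusion
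\[
\ker d_m/\operatorname{im}d_{m-1}\hookrightarrow\CF_m/\operatorname{im}d_{m-1}.
\]
Its surjectivity means that $d_m=0$.
\end{proof}

\section{Fourier--Mukai III: the whole Picard space}

\subsection{Overview}
We define $W_L$ in terms of the support $S_L$. This reduces Theorem~\ref{thm:main}(ii) to a statement about the shape of the support, which we prove by degeneration.

\subsection{The open sets $W_L$}
Let $W_L\subset T^*U$ be the complement of the union of those irreducible components of $S_L$ which are not contained in $\Lambda$. Equivalently, $\xi\in W_L$ if and only if $S_L\subset\Lambda$ in a neighborhood of $\xi$.

\begin{prop}\label{prop:W}
The set $W_L$ contains the zero section, and Theorem~\ref{thm:main}(i) holds.
\end{prop}

\begin{proof}
By \eqref{eq:SS}, any open set on which $\CF_k\simeq\gr(P_k(L))$ for all $k$ is contained in $W_L$. By \eqref{eq:complex} and Theorem~\ref{thm:zero}, this applies to a neighborhood of the zero section.

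It remains to show that $d_k=0$ on $W_L$. The image of $d_k$ is a subsheaf of the Cohen--Macaulay sheaf $\CF_{k+1}$, so its support is a union of irreducible components of $S_L$. None of these meets the zero section, by Theorem~\ref{thm:zero}. On the other hand, a component of $S_L$ contained in $\Lambda$ is a component of $\Lambda$, since $\dim\Lambda\le n$. It is then closed and conical, so it does meet the zero section. Hence the support of $\operatorname{im}d_k$ is disjoint from $W_L$.
\end{proof}

By \eqref{eq:translate}, we have $S_L=\gamma+S_{L\otimes L_\gamma}$ wherever $\gamma$ is defined. We call $s\in S_L$ \emph{centered} if there are a neighborhood $U'$ of $p(s)$ and a class $\gamma\in H^1(M_{U'},\BR(1))$ such that $S_L\subset\gamma+\Lambda$ near $s$. This is an open condition on $s$.

\begin{lem}\label{lem:centered}
Centered points are dense in $S_L$.
\end{lem}

\begin{proof}
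Let $s$ be a general point, with $S^\circ\to Z$ as in Section~\ref{sec:CM}, and let $b=p(s)$. By \eqref{eq:polar}, there is a real class $\gamma$ over a small neighborhood of $b$ with $s-\gamma(b)\in\fr_b$. We shrink $Z$ so that it lies in this neighborhood.

By Proposition~\ref{prop:CM} we have $\dim S^\circ=n$. It follows that $\fr_z=(T_Z^*B)_z$ for all $z\in Z$, and that each fiber of $S^\circ\to Z$ is open in a coset of $\fr_z$. The union $S^\sharp$ of these cosets is an affine bundle over $Z$. It is contained in $S_L$, because $S_L$ is closed and analytic. It also contains the point $\gamma(b)$.

Proposition~\ref{prop:W} for $L\otimes L_\gamma$ shows that $S_L\subset\gamma+\Lambda$ near $\gamma(b)$. As $S^\sharp$ is a connected manifold, we get $S^\circ\subset S^\sharp\subset\gamma+\Lambda$.
\end{proof}

\subsection{Degeneration}

\begin{thm}\label{thm:polar}
For every $b\in U$ we have $\fr_b^+\subset W_L$.
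\end{thm}

\begin{proof}
Let $\xi\in\fr_b^+$. We may assume that $\xi\in S_L$. Let $u:\Delta\to S_L$ be a holomorphic disc with $u(0)=\xi$ which passes through a centered point. We claim that $u(\Delta)\subset\Lambda$.

The claim implies the theorem. Indeed, take a resolution of $S_L$, and a coordinate ball in it around a point over $\xi$. By Lemma~\ref{lem:centered}, the points of the ball with centered image are dense, and each lies on a disc through the origin. So the ball maps into the closed set $\Lambda$. Since the resolution is proper, the images of such balls cover a neighborhood of $\xi$ in $S_L$.

\medskip\noindent{\bf Step 1.}
After shrinking $\Delta$ slightly, choose a projective resolution $Y$ of $(M\times_B\Delta)_{\mathrm{red}}$. Every component of $Y$ dominates $\Delta$, since $\pi$ is flat. The map $f:Y\to\Delta$ is smooth over the complement $\Delta^\circ$ of a finite set. Pulling back $\theta$ along $Y\to X$ gives a class
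\[
\vartheta\in H^1(Y,\CO_Y).
\]
Its restriction to a fiber $Y_t$ is the pullback of $u(t)\in H^1(M_{p(u(t))},\CO)$.

For $t\in\Delta^\circ$, Hodge theory identifies $H^1(Y_t,\BR(1))$ with $H^1(Y_t,\CO)$. So $\vartheta$ defines a real analytic section $\rho$ of the flat bundle associated with $R^1f_*\BR(1)$ on $\Delta^\circ$. By assumption, there is a real class $\gamma$ such that $u(t)\in\gamma+\Lambda$ for all $t$ in some nonempty open subset of $\Delta^\circ$. For these $t$, Lemma~\ref{lem:affine} gives $\rho(t)=\gamma|_{Y_t}$. Thus $\rho$ is flat on an open subset, and hence on all of $\Delta^\circ$.

\medskip\noindent{\bf Step 2.}
We show that $\rho=0$. For this we may pass to a ramified cover of a small disc around $0$. By semistable reduction, we may then assume that $Y_0$ is a reduced normal crossing divisor and that all other fibers are smooth. We use two standard facts about such a projective family. Every monodromy invariant class on a smooth fiber extends to $Y$, by the local invariant cycle theorem \cite{Cl}. The sheaf $R^1f_*\CO_Y$ is locally free \cite{St}.

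By the first fact, $\rho$ comes from a class $\widetilde\rho\in H^1(Y,\BR(1))$. The sections of $R^1f_*\CO_Y$ defined by $\widetilde\rho$ and $\vartheta$ agree away from $0$. By the second fact they agree everywhere, so
\[
\widetilde\rho|_{Y_0}=\xi|_{Y_0}\in H^1(Y_0,\CO_{Y_0}).
\]
The left side lies in $H^1(Y_0,\BR(1))$. The right side lies in $\fr^+(Y_0)$, because $\xi\in\fr^+(M_b)$. By \eqref{eq:polar}, we get $\widetilde\rho|_{Y_0}=0$ in $H^1(Y_0,\BR(1))$. Then $\widetilde\rho$ vanishes on the nearby fibers, and $\rho=0$.

\medskip\noindent{\bf Step 3.}
We have shown that $u(t)|_{Y_t}=0$ for all $t\in\Delta^\circ$. Since $Y_t$ surjects onto the corresponding fiber of $\pi$, Lemma~\ref{lem:affine} gives $u(t)\in\Lambda$. This proves the claim.
\end{proof}

By the polar decomposition, the sets $e_L(W_L)$ therefore cover $P$.

\subsection{Local systems of finite order}

\begin{lem}\label{lem:rational}
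Assume that $L$ has finite order. For every $s\in S_L\cap T_b^*B$, the class $s|_{J_b}\in H^1(J_b,\CO)=H^1(J_b,\BR(1))$ lies in $H^1(J_b,\BQ(1))$.
\end{lem}

\begin{proof}
We may assume that $U$ is a small neighborhood of $b$. Write $s=\gamma(b)+\xi$ with $\gamma\in H^1(M_U,\BR(1))$ and $\xi\in\fr_b^+$. By Theorem~\ref{thm:polar} and Proposition~\ref{prop:W}, we have $\xi\in\mathrm{SS}(P_k(L\otimes L_\gamma))$ for some $k$. Let $Z$ be an irreducible component through $b$ of the support of $P_k(L\otimes L_\gamma)$.

For $z$ in a dense open subset of $Z$, the decomposition theorem gives $H^*(M_z,L\otimes L_\gamma)\neq0$. By Lemma~\ref{lem:orbit}(b), the class $\gamma|_{J_z}$ is then rational. Restriction to $J_z$ is defined over $\BQ$, so some $\gamma'\in H^1(M_U,\BQ(1))$ has the same restriction. By Lemma~\ref{lem:affine}, this means that
\begin{equation}\label{eq:Baire}
\gamma(z)-\gamma'(z)\in\Lambda.
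\end{equation}
There are countably many $\gamma'$, and for each of them \eqref{eq:Baire} is a closed analytic condition on $z$. By Baire's theorem, a single $\gamma'$ satisfies \eqref{eq:Baire} on all of $Z$. Taking $z=b$ gives $s|_{J_b}=\gamma|_{J_b}=\gamma'|_{J_b}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Only the last assertion of (ii) remains. Write a given point of $P$ over $b$ as $l=e_L(\xi)$, where $L$ has finite order and $U$ is a small neighborhood of $b$. Choose $\gamma\in H^1(M_U,\BR(1))$ with $\xi-\gamma(b)\in\fr_b^+$. By Theorem~\ref{thm:polar} for $L\otimes L_\gamma$, there is a neighborhood $O$ of $\xi$ with $S_L\cap O\subset\gamma+\Lambda$.

By Lemma~\ref{lem:affine}, a class $\gamma'\in H^1(M_U,\BR(1))$ satisfies $S_L\cap O\subset\gamma'+\Lambda$ if and only if
\[
\gamma'|_{J_{p(s)}}=s|_{J_{p(s)}}\qquad\text{for all }s\in S_L\cap O.
\]
By Lemma~\ref{lem:rational}, this is a system of rational affine linear equations on a finite-dimensional space. It has the real solution $\gamma$, so it has a rational solution $\gamma'$. Then $L'=L\otimes L_{\gamma'}$ has finite order, the point $\xi-\gamma'(b)$ lies in $W_{L'}$, and its image under $e_{L'}$ is $l$.
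\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:supp}]
The inclusion $\subset$ follows from Theorem~\ref{thm:main}(i,ii). The other inclusion follows from (iii), which makes $\gr(P_k(L))$ a subquotient of $\CF_k(L)$. For the cohomology formula, Theorem~\ref{thm:polar} allows us to take the derived fiber of (i) at $\xi$, and we conclude by base change.
\end{proof}

\section{Integrable systems}

\subsection{Overview}
We now assume that $\pi$ is algebraic, with integral fibers and a section $s_B$. We prove Corollary~\ref{cor:MSY} and Proposition~\ref{prop:sharp}.

\subsection{Proof of Corollary~\ref{cor:MSY}}
We recall the conventions of \cite[Section 1]{MSY}. The smooth locus $A\subset M$ of $\pi$ is a commutative group scheme with unit $s_B$, and $\CL$ is normalized to be trivial along $s_B$. The formal neighborhoods of $B$ in $T^*B$ and $P$ are identified by an isomorphism of formal groups. Its differential is the composition $T^*B\simeq\mathrm{Lie}(A)\simeq\mathrm{Lie}(P)$ given by $\sigma$ and $\Theta$.

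\medskip\noindent{\bf Step 1.}
We first write the normalized kernel as an exponential. The complement of $A$ has codimension at least $2$, so $\Theta|_A\otimes[-1]^*\Theta|_A$ extends to a line bundle $\Theta'$ on $M$. Let $\eta'\in H^1(M,\Omega_M^1)$ be a nonzero multiple of its Atiyah class. Let $\theta'\in H^1(M,\pi^*T_B)$ be the image of $\eta'$ under the map $\Omega_M^1\to\pi^*T_B$ given by contraction with the $v_j$. The inversion fixes $s_B^*\eta'\in H^1(B,s_B^*\Omega_M^1)$, and it acts by $-1$ on the quotient $s_B^*\Omega^1_{A/B}\simeq T_B$. Hence $s_B^*\theta'=0$.

Viewing $T_B$ as the linear functions on $T^*B$, we obtain a line bundle $\CN'=\exp(\theta')$ on $\hat X=M\times_B\hat B$ which is trivial along $s_B$. Its classifying map is a homomorphism of formal groups, so it is determined by its differential. The differential can be computed on the smooth fibers, where $\Theta'$ is numerically equivalent to $\Theta^{\otimes2}$. Therefore $\CN'\simeq\CL^\vee|_{\hat X}$ for the right choice of the multiple $\eta'$.

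\medskip\noindent{\bf Step 2.}
We replace the Dolbeault algebra by an algebraic one. Let $g:M^\natural\to M$ be the affine bundle of connections on $\Theta'$, and set $\CR=g_*\Omega^\bullet_{M^\natural/M}$, with differential $\delta$. This is a graded commutative resolution of $\CO_M$ by flat quasi-coherent sheaves. The class $\eta'$ is represented by a multiple of the tautological cocycle in $\Omega_M^1\otimes\CR^1$, and $\theta'$ by its contraction. The completed tensor product
\[
\prod_{m\ge0}\CR\otimes\pi^*\mathrm{Sym}^mT_B
\]
resolves $\CO_{\hat X}$. With the differential $\delta+\theta'$ it resolves $\CN'$: on an affine open set we have $\theta'=\delta h$, and we may conjugate by $\exp(h)$.

The calculation in Proposition~\ref{prop:twist} now applies, with $(\delta,\eta',\theta')$ in place of $(\dbar,\eta,\theta)$. It shows that the Koszul complex of $\lambda$ is isomorphic to its tensor product with $\CN'$ in the derived category of $\hat X$. Pushing forward and using the theorem on formal functions, we obtain the algebraic form of \eqref{eq:complex}:
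\[
\gr(P_k)|_{\hat B}\simeq\CH^k\big(\FM(\Omega_M^\bullet)|_{\hat B},\ d\big).
\]

\medskip\noindent{\bf Step 3.}
The vanishing of $d$ can be checked over the completed local ring at each closed point of $\hat B$. Over this ring $\CN'$ is isomorphic to $\CN$, after rescaling the fibers of $T^*B$ by a nonzero constant. The rescaling only multiplies $\lambda$ by a constant. So $d=0$ by Theorem~\ref{thm:zero}. \qed

\subsection{Proof of Proposition~\ref{prop:sharp}}
(i) Let $\Sigma\to\BA^1$ be the minimal resolution of the Weierstrass fibration $y^2=x^3+tx$, with the symplectic form $dt\wedge dx/y$. Its only singular fiber $\Sigma_0$ consists of two tangent rational curves. Translation $\tau$ by the $2$-torsion section $x=y=0$ is a symplectic involution which exchanges these curves. Let $E$ be an elliptic curve with a point $e_0$ of order $2$, and set
\[
M=\big(\Sigma\times E\times\BA^1\big)\big/\big\langle(\tau,\,+e_0,\,\mathrm{id})\big\rangle\longrightarrow B=\BA^2.
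\]
The involution is free and preserves the product symplectic form. All fibers of the quotient are integral, and the zero section of the product gives a section. So this is an integrable system.

Let $L$ be the local system of order $2$ defined by the double cover, and let $Z=\{t=0\}\subset B$. The involution $\tau$ acts trivially on the cohomology of the smooth fibers of $\Sigma$, and the anti-invariant part of $H^*(\Sigma_0)$ is a line in degree $2$. Therefore
\[
R\pi_*L\simeq\bigoplus_j\BC_Z[-2-j]\otimes H^j(E,\BC),\qquad P_1(L)\simeq\BC_Z[1].
\]
By Corollary~\ref{cor:supp}, the support of $\FM(\Omega_M^1)$ contains $e_L(T_Z^*B)$.

For $b\in Z$, the map $M_b\to E'=E/\langle e_0\rangle$ is a fiber bundle with simply connected fiber $\Sigma_0$. So $\Pic^0(E')$ maps isomorphically onto the maximal compact subgroup of $\Pic^0(M_b)$. It follows that the affine part $\exp(\fr_b)$ contains no torus, and hence has no torsion. The local system $L|_{M_b}$ is pulled back from $E'$, so $e_L(0)$ is a point of order $2$ in $\Pic^0(M_b)$. It lies outside $\exp(\fr_b)$. We conclude by \eqref{eq:SS} and Lemma~\ref{lem:affine}.

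\medskip
(ii) Let $M\to\BA^1$ be the Weierstrass fibration $y^2=x^3+t$. It is an integrable system with one singular fiber, which is cuspidal. We have $\check M\simeq M$, and $P$ is the complement of the cusp. By Corollary~\ref{cor:supp}, the support of $\FM(\Omega_M^1)$ over $t\neq0$ is the zero section. Since $P_1$ has nontrivial monodromy around $0$, its singular support contains $T_0^*\BA^1$. So the support of $\FM(\Omega_M^1)$ also contains $\exp(T_0^*\BA^1)=\Pic^0(M_0)$.

Near the cusp, the reduced support of any coherent extension is therefore the cuspidal curve. The singular support of a Hodge module on a curve is contained in a union of the zero section and some fibers, so it has at worst nodes. Hence the two cannot be locally isomorphic. \qed

\end{document}
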